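# The motivic Freudenthal theorem and the conjectures of Murthy and Suslin in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Freudenthal theorem for $\mathbb P^1$-suspension over every perfect field, without inverting the characteristic. We also prove Murthy's splitting conjecture, and Suslin's cancellation conjecture for smooth affine varieties, over every algebraically closed field, including in characteristic 2.

## 1. Introduction

Write $S^{r,q}=S^{r-q}\wedge\mathbb G_m^{\wedge q}$ and $Q=\Omega^\infty_{\mathbb P^1}\Sigma^\infty_{\mathbb P^1}$. Following [ABH], let $O(S^{r,q})$ be the class of pointed motivic spaces whose $S^{r,q}$-nullification is contractible.

### Previous results

**Suspension.** Voevodsky asked for a motivic Freudenthal theorem. Asok, Bachmann and Hopkins [ABH] proved Theorem A below for $q\ge2$ in characteristic $0$. In characteristic $p$ they obtained a version with $p$ inverted. Their proof uses symmetric powers and the norm residue theorem. They remark that unpublished work of Morel should allow $q=1$.

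**Splitting.** Murthy's conjecture [Mu] is the statement of Theorem B. Asok and Fasel proved it for $d\le4$ in characteristic $\ne2$ [AF1, AF2]. It is proved for all $d$ in characteristic $0$ in [ABH].

**Cancellation.** Suslin proved cancellation in rank $\ge d$ on affine $d$-folds over algebraically closed fields [S2]. It fails in rank $d-2$ [MK], and Suslin's conjecture concerns rank $d-1$. For smooth varieties, Fasel, Rao and Swan settled the stably free case when $(d-1)!$ is invertible [FRS]. Asok and Fasel settled $d=3$ in characteristic $\neq2$ [AF1], and Fasel settled all $d$ when $d!$ is invertible [F].

### New results

**Theorem A.** Let $k$ be a perfect field, and let $\mathcal X\in O(S^{r,q})$ with $q\ge1$ and $r-q\ge2$. Then the fibres of
$$\mathcal X\to\Omega^{2,1}\Sigma^{2,1}\mathcal X\qquad\text{and}\qquad \mathcal X\to Q\mathcal X$$
lie in $O(S^{a,2q})$, where $a=\min(2r-1,\ r+2q-1)$.

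In particular, for $n\geq 3$ the sheaf $\pi_i(\mathbb A^n\smallsetminus0)$ is $\mathbb P^1$-stable when $i\le2n-4$.

In the next two theorems, $X$ is a smooth connected affine variety of dimension $d\ge2$ over an algebraically closed field of any characteristic.

**Theorem B.** A vector bundle $E$ of rank $d-1$ on $X$ has a trivial summand of rank one if and only if $c_{d-1}(E)=0$ in $CH^{d-1}(X)$.

**Theorem C.** Stably isomorphic vector bundles of rank $d-1$ on $X$ are isomorphic.

We do not treat Suslin's conjecture for singular varieties. Theorem A has two further consequences.

**Theorem D.** Let $k$ be a perfect field.

1. Let $E$ be a vector bundle of rank $n\ge3$ on a smooth affine $k$-scheme $X$ of dimension at most $2n-3$. Then $E$ has a trivial summand of rank one if and only if the zero section $\mathbf 1_X\to\Sigma^\infty\mathrm{Th}(E)$ is null in $\mathrm{SH}(X)$.
2. If $k$ has characteristic $p>2$ and $n\ge4$, there is an exact sequence of sheaves
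$$0\to\mathbf K^M_{n+2}/24\to\pi_n(\mathbb A^n\smallsetminus0)\to\pi_1(\mathbb G_m^{\wedge n}\wedge\mathrm{kq})\to0,$$
where $\mathrm{kq}$ is very effective hermitian $K$-theory.

The sheaf in (2) was described in characteristic $0$ in [ABH], following a conjecture of Asok and Fasel.

### Method and credit

Our strategy for Theorem A has parallels in the work of Bachmann and Hopkins on Eilenberg–Mac Lane spaces at the characteristic [BH]. They abandon cycles and symmetric powers for a model freely generated by transfers. They filter free objects by arity, and arity $m$ multiplies effectivity by $m$ [BH, §§4.4–4.5]. They avoid resolution of singularities by using open subsets whose complements have known codimension [BH, §2.5].

We apply the idea of filtering by arity to $Q$ itself, with framed transfers in place of their finite étale transfers. The part of arity at least 2 is a double point locus, and a functorial perturbation shows that it has codimension $2q$. This is an algebraic form of Whitney's general position argument. Section 2 parallels the cellularity calculus of [ABH], and we include proofs. A theorem of [BH] is used only for Theorem D(2).

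Theorems B and C need to know that a contraction of $\pi_n(\mathbb A^n\smallsetminus0)$ is torsion. For $n\ge4$ this follows from Theorem A. For all $n\ge2$ it also follows from a rational computation in [AFH], so these two theorems can be read independently of Theorem A. Playing torsion against divisibility, and removing twists on curves, are ideas of Fasel [F]. The main new point there is the general vanishing result in Lemma 6.2.

## 2. Effectivity

Let $k$ be perfect. Sheaves and cohomology are Nisnevich unless stated otherwise. An object is *$c$-connective* if its homotopy sheaves vanish in degrees below $c$. Put $T=\mathbb A^1/\mathbb G_m$ and $\mathcal S=\mathrm{SH}^{S^1}(k)$. We have adjunctions
$$\Sigma^\infty_s:\mathrm{Spc}(k)_*\rightleftarrows\mathcal S:\Omega^\infty_s,\qquad\sigma^\infty:\mathcal S\rightleftarrows\mathrm{SH}(k):\omega^\infty .$$
The functor $\omega^\infty$ preserves colimits, since $\sigma^\infty$ preserves compact objects. We omit $\Sigma^\infty_s$ when the context is clearly stable.

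We use the following results of Morel [Mo].

- Motivic localization and $\omega^\infty\sigma^\infty$ preserve connectivity.
- Homotopy sheaves of objects of $\mathcal S$, and abelian homotopy sheaves of connected motivic spaces, are strictly $\mathbb A^1$-invariant.
- Contraction $M\mapsto M_{-1}$ is exact. We have $\pi_i\Omega^{1,1}=(\pi_i)_{-1}$ on $\mathcal S$ and on connected spaces.
- If $\mathcal X$ is $c$-connective and $c\ge2$, the fibre of $\mathcal X\to\Omega^\infty_s\Sigma^\infty_s\mathcal X$ is $(2c-1)$-connective.

Let $\mathcal S(q)$ be the localizing subcategory generated by the objects $\mathbb G_m^{\wedge q}\wedge U_+$ with $U$ smooth. Let $\mathcal S(c,q)$ consist of its $c$-connective objects. This class is closed under colimits and extensions, and smash products add the indices.

A pointed space is *$q$-effective* if its suspension spectrum lies in $\mathcal S(q)$. It has *type $(c,q)$* if it is also $c$-connective. A strictly $\mathbb A^1$-invariant sheaf $M$ is *$q$-small* if $M_{-q}=0$. We write $\underline{\mathrm{Hom}}$ for the internal mapping spectrum.

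**Lemma 2.1.** For a $c$-connective $E\in\mathcal S$, the following are equivalent.

(a) $E\in\mathcal S(q)$.

(b) $\underline{\mathrm{Hom}}(E,M)=0$ for every $q$-small $M$.

(c) $E$ lies in the closure under colimits and extensions of the objects $S^{c+q,q}\wedge U_+$, with $U$ smooth affine.

*Proof.* Clearly (c) implies (a), and (a) implies (b).

Assume (b). The class in (c) is the connective part of a $t$-structure [L1, 1.4.4.11]. Let $E'\to E\to E''$ be the truncation triangle. Then $E''$ is $c$-connective and $(\pi_iE'')_{-q}=0$ for $i\ge c$, so all its homotopy sheaves are $q$-small. It satisfies (b), because $E$ and $E'$ do. If $E''$ were nonzero, the map to its lowest homotopy sheaf would contradict (b). ∎

For $c\ge2$, **the spaces of type $(c,q)$ are exactly those in $O(S^{c+q,q})$.** Indeed, by [ABH, §3.1], spaces in that class are $c$-connective, and the nullification $\mathcal X\to\mathcal X'$ of a connected space is built by coning off maps from spaces $S^{c+q+j,q}\wedge U_+$ with $j\ge0$. So a $c$-connective $\mathcal X$ is $q$-effective if and only if $\mathcal X'$ is. The space $\mathcal X'$ is $c$-connective with $q$-small homotopy sheaves. By Lemma 2.1(b), applied to its lowest homotopy sheaf, it is $q$-effective only if it is contractible.

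**Lemma 2.2.** If $B$ is closed of codimension at least $m$ in a smooth scheme $P$, then $P/(P\smallsetminus B)\in\mathcal S(m,m)$.

*Proof.* Since $k$ is perfect, $B$ has a finite stratification by smooth subschemes with trivial normal bundles. By homotopy purity, the quotient is an iterated extension of objects $T^j\wedge V_+$ with $j\ge m$. ∎

**Lemma 2.3.** Let $f:\mathcal X\to\mathcal Y$ be a pointed map with fibre $F$, where $\mathcal Y$ is simply connected. Then $F$ is $q$-effective if and only if $\operatorname{cof}f$ is.

*Proof.* Put $G=\Omega\mathcal Y$, which is connected. Then $f$ is the map $F_{hG}\to *_{hG}$. The bar construction gives $\Sigma^\infty_s\operatorname{cof}f$ an exhaustive filtration with graded pieces
$$\Sigma^iG^{\wedge i}\wedge\Sigma F,\qquad i\ge0.\tag{1}$$
This proves "only if".

Conversely, let $M$ be $q$-small and put $N=\underline{\mathrm{Hom}}(\Sigma F,M)$. This spectrum is bounded above. Suppose that it is nonzero, with top homotopy sheaf in degree $t$. Then $\underline{\mathrm{Hom}}(\Sigma^iG^{\wedge i},N)$ lies in degrees $\le t-2i$. Hence
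$$\operatorname{fib}\big(\underline{\mathrm{Hom}}(\operatorname{cof}f,M)\to N\big)\ \text{ lies in degrees }\le t-2.\tag{2}$$
So $\underline{\mathrm{Hom}}(\operatorname{cof}f,M)\ne0$. Lemma 2.1 now proves "if". ∎

**Lemma 2.4.** Let $E\in\mathcal S$ be $c$-connective, with $c\ge1$. Then $E\in\mathcal S(q)$ if and only if $\Omega^\infty_sE$ is $q$-effective. In that case the cofibre of $\Sigma^\infty_s\Omega^\infty_sE\to E$ lies in $\mathcal S(2c+1,2q)$.

*Proof.* Put $E_j=\Omega^\infty_s\Sigma^jE$, so that $E=\operatorname{colim}\Sigma^{-j}\Sigma^\infty_sE_j$. The map $*\to E_{j+1}$ has fibre $E_j$.

If $E_0$ is $q$-effective, so are all $E_j$ by Lemma 2.3, and hence so is $E$. By (1), the cofibre of $\Sigma^{-j}E_j\to\Sigma^{-j-1}E_{j+1}$ is built from the objects $\Sigma^{i-j}E_j^{\wedge(i+1)}$ with $i\ge1$. These lie in $\mathcal S(2c+1,2q)$.

If $E_0$ is not $q$-effective, choose a $q$-small $M$ with $\underline{\mathrm{Hom}}(E_0,M)\ne0$, and let $t$ be its top degree. Put $N_j=\underline{\mathrm{Hom}}(\Sigma^{-j}E_j,M)$. By (2) and induction, the fibre of $N_j\to N_0$ lies in degrees $\le t-2$. The same holds in the limit, so $\underline{\mathrm{Hom}}(E,M)\ne0$. ∎

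## 3. The arity estimate

Fix $q\ge1$ and a smooth affine scheme $U$. Put $Y=U_+\wedge T^q$.

**Proposition 3.1.** The cofibre of $\Sigma^\infty_sY\to\Sigma^\infty_sQY$ lies in $\mathcal S(2q,2q)$.

We use Voevodsky's framed correspondences. For a $k$-algebra $A$, an element of $\mathrm{Fr}_N(A)$ is represented by an étale map $\pi:W\to\mathbb A^N_A$ with $W$ affine, together with maps
$$\phi:W\to\mathbb A^{q+N},\qquad g:W\to U.$$
We require that the zero scheme $Z=\phi^{-1}(0)$ is finite over $A$ and that $\pi|_Z$ is a closed immersion. A datum is identified with its restriction to any affine étale neighbourhood of $Z$ in $W$.

The functor $\mathrm{Fr}_N$ commutes with filtered colimits. For noetherian $A$ we may equivalently regard $\phi$ and $g$ as defined on the henselization of $\mathbb A^N_A$ along $Z$. Restricting to smooth algebras gives a presheaf on smooth affine schemes, pointed by $Z=\emptyset$. We have $\mathrm{Fr}_0=Y$, and $\phi\mapsto(\phi,x_{N+1})$ defines $\mathrm{Fr}_N\to\mathrm{Fr}_{N+1}$.

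**Theorem (Garkusha–Panin).** The motivic localization of $\operatorname{colim}_N\mathrm{Fr}_N$ is $QY$, compatibly with the maps from $Y$.

This is [GP, Theorem 4.1], originally proved over infinite perfect fields of characteristic $\ne2$. For characteristic 2 see [DP]. For arbitrary perfect fields see [EHKSY, §§2–3]. No group completion is needed because $q\ge1$.

It therefore suffices to prove $\mathrm{Fr}_N/Y\in\mathcal S(2q,2q)$ for each $N\ge1$. Fix $N$ and write $\mathrm{Fr}=\mathrm{Fr}_N$.

For $s\in\mathrm{Fr}(A)$, let $B(s)\subset\operatorname{Spec}A$ be the support of $\operatorname{coker}(A\to\mathcal O(Z))$. This closed set consists of the points where the fibre of $Z$ has degree at least 2. Its formation commutes with base change. Let $\mathrm{Fr}^{\le1}\subset\mathrm{Fr}$ be the subfunctor where $B(s)=\emptyset$, that is, where $Z\to\operatorname{Spec}A$ is a closed immersion.

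### Step 1. Arity at least two

**Lemma 3.2.** Let $(R,J)$ be a henselian pair. Let $Z'$ be an affine $R$-scheme of finite type whose special fibre $Z'_0=Z'\otimes R/J$ is finite over $R/J$. Then there is a unique open and closed subscheme $Z^f\subset Z'$ that contains $Z'_0$ and is finite over $R$.

*Proof.* Let $\bar R$ be the integral closure of $R$ in $\mathcal O(Z')$. By Zariski's main theorem, the quasi-finite locus $Z''\supset Z'_0$ of $Z'$ is open in $\operatorname{Spec}\bar R$. So $Z'_0$ is open in $\operatorname{Spec}\bar R/J\bar R$, and it is closed there by finiteness.

The pair $(\bar R,J\bar R)$ is henselian, so $Z'_0$ lifts to an open and closed $Z^f\subset\operatorname{Spec}\bar R$. The closed set $Z^f\smallsetminus Z''$ misses the special fibre, so it is empty. Thus $Z^f$ is open in $Z'$, and it is integral and of finite type over $R$. It is therefore finite, and closed in $Z'$. Uniqueness holds because a finite $R$-scheme with empty special fibre is empty. ∎

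**Lemma 3.3.** $\mathrm{Fr}/\mathrm{Fr}^{\le1}\in\mathcal S(2q,2q)$.

*Proof.* **A functorial perturbation.** Let $\Lambda$ be the vector space of affine-linear maps $\mathbb A^N\to\mathbb A^{q+N}$. For a smooth algebra $A$ with $X=\operatorname{Spec}A$, let $\operatorname{Spec}A'$ be the henselization of $X\times\Lambda$ along $X\times0$.

Let $s=(W,\phi,g)\in\mathrm{Fr}(A)$. On $W_{A'}$ put
$$\phi'=\phi+\lambda\circ\pi,$$
where $\lambda\in\Lambda(A')$ is the universal point. The zero scheme $Z'$ of $\phi'$ has special fibre $Z$. Let $Z^f\subset Z'$ be given by Lemma 3.2. By Nakayama's lemma, $Z^f\to\mathbb A^N_{A'}$ is a closed immersion. Inverting a function that is $1$ on $Z^f$ and $0$ on $Z'\smallsetminus Z^f$, we obtain
$$\theta(s)=(\phi',g)\in\mathrm{Fr}(A'),\qquad\theta(s)|_{\lambda=0}=s.$$

Shrinking $W$ replaces $Z^f$ by a finite étale $Z^f$-scheme with the same special fibre, hence by an isomorphic scheme. So $\theta(s)$ is well defined. It is natural in $A$ by the uniqueness in Lemma 3.2.

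**The codimension.** The element $\theta(s)$ descends to every sufficiently small affine étale neighbourhood $P$ of $X\times0$ in $X\times\Lambda$. There it is given by $\phi+\lambda\pi$ on an open subset of $W\times_XP$. We claim that its locus $B_P\subset P$ has codimension at least $2q$.

We may assume that $X$ has pure dimension $e$. Take a geometric point of $B_P$ lying over $(x,\lambda)$. Then $\phi+\lambda\pi$ vanishes on a length 2 subscheme $\xi\subset W_x$ that $\pi$ embeds in $\mathbb A^N$.

Such a $\xi$ is a pair of points or a point with a tangent direction. So the pairs $(x,\xi)$ are parametrized by varieties of dimension at most $e+2N$. Affine-linear functions restrict surjectively onto the functions on any length 2 subscheme of $\mathbb A^N$. Hence each $(x,\xi)$ imposes exactly $2(q+N)$ independent affine-linear conditions on $\lambda$. Since $P\to X\times\Lambda$ is étale,
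$$\dim B_P\le e+2N+\dim\Lambda-2(q+N)=\dim P-2q.$$

**The retraction.** Let $\mathcal I$ be the category of pairs $(A,s)$ with $A$ smooth and $s\in\mathrm{Fr}(A)$. Put $D(A,s)=X/(X\smallsetminus B(s))$. A presheaf is the colimit of the representables over it, and colimits of presheaves are universal. Therefore
$$\mathrm{Fr}/\mathrm{Fr}^{\le1}=\operatorname{colim}_{\mathcal I^{op}}D.$$

Let $E\in\mathcal S$ satisfy $\mathrm{Map}(E',E)\simeq*$ for all $E'\in\mathcal S(2q,2q)$, and put $\Gamma=\mathrm{Map}(D(-),E)$. By Lemma 2.1, $\mathcal S(2q,2q)$ is the connective part of a $t$-structure. So it suffices to prove that $\lim_{\mathcal I}\Gamma$ is contractible for all such $E$.

Extend $\Gamma$ by filtered colimits to a functor $\hat\Gamma$ on $\mathrm{Ind}(\mathcal I)$. The restriction map
$$\rho:\lim_{\mathrm{Ind}(\mathcal I)}\hat\Gamma\to\lim_{\mathcal I}\Gamma$$
is an equivalence. Indeed, each side is a space of natural transformations from the constant functor $*$, and that functor preserves filtered colimits.

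Since $\mathrm{Fr}$ commutes with filtered colimits, $\mathrm{Ind}(\mathcal I)$ is the category of pairs $(A,s)$ with $A$ ind-smooth. Thus $\Theta(A,s)=(A',\theta(s))$ is a functor $\mathcal I\to\mathrm{Ind}(\mathcal I)$. Setting $\lambda=0$ gives a natural transformation from $\Theta$ to the inclusion. So $\rho$ factors through $\lim_{\mathcal I}\hat\Gamma\Theta$. By the codimension bound and Lemma 2.2,
$$\hat\Gamma\Theta(A,s)=\operatorname{colim}_P\mathrm{Map}\big(P/(P\smallsetminus B_P),E\big)\simeq*.$$
The equivalence $\rho$ therefore factors through a contractible space. ∎

### Step 2. Linearization in arity one

Let $H\subset\Lambda$ be the open set of maps with injective linear part. Let $H_0\subset H$ be the closed subscheme of maps that have a zero.

Define $\mathrm{Lin}(A)$ to be the set of triples $(I,\ell,u)$ in which $I\subset A$ is an ideal, $(\ell,u)\in(H\times U)(A^h_I)$, and $\ell^{-1}(H_0)=\operatorname{Spec}A/I$. Evaluating on henselian local rings shows that
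$$\mathrm{Lin}\simeq U_+\wedge H/(H\smallsetminus H_0).$$
Taking $\phi=\ell$ and $g=u$ defines a map $\mathrm{Lin}\to\mathrm{Fr}^{\le1}$. The map $Y\to\mathrm{Fr}$ factors through it, sending $v\in\mathbb A^q$ to $\ell(x)=(v,x)$.

**Lemma 3.4.** The map $\mathrm{Lin}\to\mathrm{Fr}^{\le1}$ is a motivic equivalence.

*Proof.* Let $s\in\mathrm{Fr}^{\le1}(A)$. Then $Z=\operatorname{Spec}A/I$, embedded in $\mathbb A^N_A$ by a point $z\in(A/I)^N$. Put $R=A^h_I$. A *centre* for $s$ is a lift $x_0\in R^N$ of $z$.

Let $\widetilde{\mathrm{Fr}}\to\mathrm{Fr}^{\le1}$ and $\widetilde{\mathrm{Lin}}\to\mathrm{Lin}$ be the presheaves of elements with a chosen centre. After pullback to any smooth affine scheme, each projection has a section, and straight lines contract the total space onto that section. By universality of colimits, both projections are $\mathbb A^1$-equivalences. It suffices to deformation retract $\widetilde{\mathrm{Fr}}$ onto $\widetilde{\mathrm{Lin}}$.

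Given $(s,x_0)$, put $y=x-x_0$. The maps $\phi$ and $g$ are defined on the henselization of $R[y]$ along the ideal $\mathfrak a=(I,y)$ of $Z$. Let $\ell$ be the affine-linear map over $R$ with $\ell\equiv\phi\bmod(y)^2$. On the henselization of $R[y,t]$ along $(I,y)$, define
$$\phi_t=\ell+t(\phi-\ell),\qquad g_t(y)=g(ty).$$
Since $\phi_t\equiv\phi\bmod\mathfrak a^2$, the components of $\phi_t$ generate $\mathfrak a$ by Nakayama's lemma. We obtain a natural map $\widetilde{\mathrm{Fr}}(A)\to\widetilde{\mathrm{Fr}}(A[t])$. It is the identity at $t=1$, and it is constant on $\widetilde{\mathrm{Lin}}$.

It remains to check that it lands in $\widetilde{\mathrm{Lin}}$ at $t=0$. The map $g_0$ is a point of $U(R)$. Since $\Omega_{Z/A}=0$, the linear part of $\ell$ is injective at every point of $Z$, and hence on $\operatorname{Spec}R$. So $\ell\in H(R)$, and the zero scheme of $\ell$ maps isomorphically onto $\ell^{-1}(H_0)$. The equality $(\ell)+\mathfrak a^2=\mathfrak a$ shows that $Z$ is open and closed in this scheme. Its complement is closed in $\operatorname{Spec}R$ and misses $V(I)$, so it is empty. ∎

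### Step 3. The linear part

**Lemma 3.5.** $\mathrm{Lin}/Y\in\mathcal S(2q,2q)$.

*Proof.* Let $V$ be the variety of injective linear maps $\mathbb A^N\to\mathbb A^{q+N}$, and let $\mathcal N\to V$ be the cokernel bundle. Put $G=GL_{q+N}$. Consider the maps
$$G\times^{GL_q}\mathbb A^q\to H\to\mathcal N.$$
The first sends $(\gamma,v)$ to $x\mapsto\gamma(v,x)$. The second sends $x\mapsto b+Mx$ to $(M,\ b\bmod\operatorname{im}M)$.

The second map and the composite are Zariski-locally trivial bundles of affine spaces. The zero section of $\mathcal N$ pulls back to $H_0$ and to $G/GL_q$. Hence
$$\mathrm{Lin}\simeq U_+\wedge(G_+\wedge T^q)_{hGL_q},$$
and the map from $Y$ is induced by $GL_q\subset G$. So $\mathrm{Lin}/Y$ is a colimit of objects $U_+\wedge K\wedge(GL_q^{\times j})_+\wedge T^q$, where $K=\operatorname{cof}(GL_q\to G)$. It suffices to show that $\operatorname{cof}(GL_{m-1}\to GL_m)\in\mathcal S(q,q)$ for $m>q$.

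There is a motivic fibre sequence $GL_{m-1}\to GL_m\to\mathbb A^m\smallsetminus0$ [Mo, AHW]. Its base is the suspension of $S^{2m-2,m}$. Colimits in $\mathrm{Spc}(k)$ are universal [H2, Proposition 3.15]. Pulling back the suspension square therefore presents $GL_m$ as a pushout of
$$GL_{m-1}\leftarrow GL_{m-1}\times S^{2m-2,m}\to GL_{m-1},$$
where each leg, taken separately, is equivalent to the projection. The cofibre in question is thus $(GL_{m-1})_+\wedge S^{2m-1,m}$. This lies in $\mathcal S(m-1,m)\subset\mathcal S(q,q)$. ∎

Lemmas 3.3–3.5 prove Proposition 3.1.

## 4. Proof of Theorem A

We first prove the $S^1$-stable version.

**Theorem 4.1.** Let $q\ge1$ and $E\in\mathcal S(c,q)$. Then the cofibre $\Psi(E)$ of $E\to\omega^\infty\sigma^\infty E$ lies in $\mathcal S(c+q,2q)$. In particular, $\omega^\infty\sigma^\infty E\in\mathcal S(c,q)$.

*Proof.* The functor $\Psi$ is exact and preserves colimits. By Lemma 2.1(c) and a shift, we may take $c=q$ and $E=\Sigma^\infty_sY$, with $Y$ as in §3. The unit factors as
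$$\Sigma^\infty_sY\to\Sigma^\infty_sQY\to\omega^\infty\sigma^\infty E.$$
The first map has cofibre in $\mathcal S(2q,2q)$ by Proposition 3.1. So $QY$ is $q$-effective. By Lemma 2.4, the second map has cofibre in $\mathcal S(2q+1,2q)$. ∎

Now let $\mathcal X$ have type $(c,q)$ with $c\ge2$ and $q\ge1$. Put $m=\min(2c-1,\ c+q-1)$, so $m\ge2$. With $r=c+q$, Theorem A says that both fibres have type $(m,2q)$.

**The fibre $F$ of $\mathcal X\to Q\mathcal X$.** Factor this map through $\Omega^\infty_s\Sigma^\infty_s\mathcal X$. The first map has $(2c-1)$-connective fibre. The second has fibre $\Omega^\infty_s\Sigma^{-1}\Psi(\mathcal X)$, which is $(c+q-1)$-connective. So $F$ is $m$-connective.

Next consider
$$\Sigma^\infty_s\mathcal X\to\Sigma^\infty_sQ\mathcal X\to\omega^\infty\sigma^\infty\Sigma^\infty_s\mathcal X.$$
The composite has cofibre in $\mathcal S(2q)$ by Theorem 4.1. So does the second map, by Lemma 2.4. Hence so does the first, and $F$ is $2q$-effective by Lemma 2.3.

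**Lemma 4.2.** If $\mathcal Z$ has type $(c,q)$ with $c,q\ge2$, then $\Omega^{1,1}\mathcal Z$ has type $(c,q-1)$.

*Proof.* Connectivity is clear. Put $\mathcal Z_0=\mathcal Z$ and $\mathcal Z_{i+1}=\operatorname{fib}(\mathcal Z_i\to Q\mathcal Z_i)$. By what we just proved, $\mathcal Z_i$ has type $(c+i,q)$.

The functor $\omega^\infty\Sigma^{-1,-1}\sigma^\infty$ maps $\mathcal S(c,q)$ into $\mathcal S(c,q-1)$. It suffices to check this on the generators in Lemma 2.1(c), where it follows from Theorem 4.1. By Lemma 2.4, $\Omega\Omega^{1,1}Q\mathcal Z_i$ is therefore $(q-1)$-effective.

This space is the fibre of $\Omega^{1,1}\mathcal Z_{i+1}\to\Omega^{1,1}\mathcal Z_i$. For a $(q-1)$-small $M$, Lemma 2.3 now gives
$$\underline{\mathrm{Hom}}(\Omega^{1,1}\mathcal Z,M)\simeq\underline{\mathrm{Hom}}(\Omega^{1,1}\mathcal Z_i,M)\quad\text{for all }i.$$
The right side lies in degrees $\le-c-i$, so the left side is zero. ∎

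**The fibre of $\mathcal X\to\Omega^{2,1}\Sigma^{2,1}\mathcal X$.** Let $F'$ be the fibre of $\Sigma^{2,1}\mathcal X\to Q\Sigma^{2,1}\mathcal X$. It has type $(m+2,2q+2)$. By Lemmas 4.2 and 2.3, $\Omega^{2,1}F'$ has type $(m+1,2q+1)$.

Since $\Omega^{2,1}Q\Sigma^{2,1}\mathcal X=Q\mathcal X$, the fibre we want is the fibre of $F\to\Omega^{2,1}F'$. It is $m$-connective, and it is $2q$-effective by Lemma 2.3. This proves Theorem A. ∎

## 5. Proof of Theorem D

Let $X$ be smooth affine of dimension $d$. A $d$-connective Nisnevich sheaf of spaces on $X$ has a global section [L2, §3.7.7].

For a vector bundle $E$ of rank $n$, let $\mathcal P_E$ be the motivic localization over $X$ of $E\smallsetminus0$. Where $E$ is trivial, this is the pullback of the motivic space $\mathbb A^n\smallsetminus0$.

The quotient by the tautological section defines a map $\mathcal P_E\to BGL_{n-1}$. Its composite to $BGL_n$ classifies the pullback of $E$. By affine representability [AHW], $[X,BGL_j]$ is the set of isomorphism classes of rank $j$ bundles on $X$. So a homotopy class of sections $v$ of $\mathcal P_E$ determines a bundle $E/v$ with $E/v\oplus\mathcal O\cong E$.

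**Proof of (1).** Consider the cofibre sequence
$$\Sigma^\infty_+(E\smallsetminus0)\to\mathbf 1_X\to\Sigma^\infty\mathrm{Th}(E).$$
A nowhere vanishing section splits the first map, so the second is null.

Conversely, suppose the second map is null. Then the fibre $\mathcal P'$ of $\Omega^\infty\Sigma^\infty_+(E\smallsetminus0)\to\Omega^\infty\mathbf 1_X$ over $1$ has a global section. The natural map $\mathcal P_E\to\mathcal P'$ is locally $\mathbb A^n\smallsetminus0\to Q(\mathbb A^n\smallsetminus0)$. By Theorem A, its fibres are $(2n-3)$-connective. Since $d\le2n-3$, the section lifts to $\mathcal P_E$. ∎

**Proof of (2).** Write $\pi_i(E)_n=\pi_i(\mathbb G_m^{\wedge n}\wedge E)$. Theorem A gives $\pi_n(\mathbb A^n\smallsetminus0)=\pi_1(\mathbf 1)_n$. After inverting $p$, the unit $\pi_1(\mathbf 1)_n\to\pi_1(\mathrm{kq})_n$ is onto with kernel $\mathbf K^M_{n+2}/24$ [RSØ; R, Theorem 2.5]. It suffices to prove the same after localizing at $p$, since the kernel is then torsion and is the sum of its primary parts.

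Localize at $p$. The Witt ring of $k$ is killed by 4, so $\pi_0(\mathbf 1)_*=\pi_0(H\mathbb Z)_*$. By Bachmann's computation of the very effective slices of $\mathrm{kq}$ [B, Theorem 16], the fibre of $\mathrm{kq}\to H\mathbb Z$ is now 2-connective. So we may replace $\mathrm{kq}$ by $H\mathbb Z$. Put $C=\operatorname{cof}(\mathbf 1\to H\mathbb Z)$.

By [BH, Theorem 7.2], $H\mathbb Z=\mathrm{MGL}/(t_1,t_2,\dots)$, where the $t_i$ generate the Lazard ring. We have $H\mathbb Z\wedge\mathrm{MGL}=H\mathbb Z[b_1,b_2,\dots]$, with $b_i$ in bidegree $(2i,i)$. Modulo decomposables, the Hurewicz image of $t_i$ is a unit times $b_i$ for $i<p-1$, and is $\pm pb_{p-1}$ for $i=p-1$ [H1, §6]. The generators with $i\ge p$ do not affect homotopy sheaves in degrees below $p$. So $H\mathbb Z\wedge C$ is $(p-1)$-connective, with
$$\pi_{p-1}(H\mathbb Z\wedge C)_n=\mathbf K^M_{n+p-1}/p.$$

Since $\pi_0(\mathbf 1)_*=\pi_0(H\mathbb Z)_*$, smashing with $H\mathbb Z$ preserves the lowest homotopy module. Hence $\pi_1(C)_n=0$ and $\pi_2(C)_n=(\mathbf K^M_{n+2}/24)_{(p)}$. We get an exact sequence
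$$\pi_2(H\mathbb Z)_n\to(\mathbf K^M_{n+2}/24)_{(p)}\to\pi_1(\mathbf 1)_n\to\pi_1(H\mathbb Z)_n\to0.$$
On a field $K$, the first term is $H^{n-2}(K,\mathbb Z_{(p)}(n))$. It is $p$-divisible, because $H^i(K,\mathbb Z/p(n))=0$ for $i\ne n$ [GL]. So the first map is zero. ∎

## 6. Proofs of Theorems B and C

Let $k$ be algebraically closed, and let $X$ be smooth, connected and affine of dimension $d$. For $d=2$ both theorems concern line bundles and are immediate. Assume $d\ge3$.

### Twisted sheaves

Let $M$ be a strictly $\mathbb A^1$-invariant sheaf with an action of $\mathbb G_m$, and let $L$ be a line bundle on $X$. Write $M(L)$ for the twisted sheaf on $X$. It is Zariski-locally isomorphic to $M$. So its cohomology is computed by its Gersten complex, whose term in degree $i$ is isomorphic to
$$\bigoplus_{x\in X^{(i)}}M_{-i}(k(x))$$
[Mo, Chapter 5].

For $n\ge2$, the space $\mathbb A^n\smallsetminus0$ is $(n-1)$-connective, with $\pi_{n-1}=\mathbf K^{MW}_n$ [Mo]. It is simple, since for $n=2$ it is equivalent to $SL_2$.

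The action of $GL_n$ on its homotopy sheaves factors through the determinant, because $SL_n$ is locally generated by elementary matrices. Over a field, self-maps of $\mathbb A^n\smallsetminus0$ are classified by their degree in $GW$, and $\operatorname{diag}(u,1,\dots,1)$ has degree $\langle u\rangle$. The homotopy sheaves are unramified, so squares act trivially on them. For a bundle $E$ of rank $n$, we have
$$\pi_i\mathcal P_E=\pi_i(\mathbb A^n\smallsetminus0)(\det E).$$

**Lemma 6.1.** For $n\ge2$ and $j\ge n$, the sheaf $\pi_n(\mathbb A^n\smallsetminus0)_{-j}$ is torsion.

*Proof.* Over a field that is not formally real, $\mathbb A^n\smallsetminus0\to K(\mathbb Z(n),2n-1)$ is a rational equivalence [AFH, §5]. It therefore induces isomorphisms on rationalized homotopy sheaves [AFH, Theorem 4.3.9]. So $\pi_n(\mathbb A^n\smallsetminus0)\otimes\mathbb Q=\mathcal H^{n-1}(\mathbb Q(n))$. Its $n$-fold contraction is $\mathcal H^{-1}(\mathbb Q(0))=0$. ∎

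**Lemma 6.2.** Suppose that squares in $\mathbb G_m$ act trivially on $M$, and that $M_{-d}(k)$ is a torsion group. Then $H^d(X,M(L))=0$.

*Proof.* The group is generated by classes supported at single closed points. Fix such a point $x$.

Embed $X$ in an affine space. The polynomials of degree at most 2 that vanish at $x$ realize every 1-jet at every other point, and every differential at $x$. So $d-1$ general such polynomials cut out a smooth curve. Let $C$ be its component through $x$. The normal bundle of $C$ is trivial. It suffices to prove $H^d_C(X,M(L))=0$.

Since $C$ is affine, $\operatorname{Pic}(C)$ is a quotient of the group of $k$-points of a Jacobian. It is therefore divisible, in every characteristic. In particular $L|_C$ is a square. The Picard group is invariant for henselian pairs, so $L$ is a square on an étale neighbourhood of $C$. There $M(L)\cong M$. Excision and purity give
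$$H^d_C(X,M(L))\cong H^1(C,M'),\qquad M'=M_{-(d-1)}.$$

By [Mo, Theorem 3.37], $\operatorname{Hom}(\mathbf K_1^{MW},M')=M'_{-1}(k)=M_{-d}(k)$. After contraction, the homomorphism corresponding to $a$ sends $1\in GW(k)$ to $a$. By the Gersten complex, the pairing
$$H^1(C,\mathbf K_1^{MW})\otimes M_{-d}(k)\to H^1(C,M')$$
is therefore onto. Since $GW(k)=\mathbb Z$, the first factor is $\operatorname{Pic}(C)$. The tensor product of a divisible group and a torsion group is zero. ∎

These two lemmas give, for every line bundle $L$,
$$H^d\big(X,\pi_n(\mathbb A^n\smallsetminus0)(L)\big)=0\qquad\text{for }n=d-1\text{ and }n=d.\tag{3}$$

**Lemma 6.3.** Let $L$ be a line bundle on $X$.

(a) $H^{d-1}(X,\mathbf K^M_d/\ell)=0$ for every prime $\ell$, and $H^{d-1}(X,\mathbf K^M_d)$ is divisible.

(b) The map $H^{d-1}(X,\mathbf K^{MW}_d(L))\to H^{d-1}(X,\mathbf K^M_d)$ is bijective.

(c) The map $H^{d-1}(X,\mathbf K^{MW}_{d-1}(L))\to CH^{d-1}(X)$ is injective.

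*Proof.* (a) The coniveau spectral sequence identifies $H^{d-1}(X,\mathbf K^M_d/\ell)$ with $H^{2d-1}(X,\mathbb Z/\ell(d))$. Over an algebraically closed field, motivic cohomology of weight $\dim X$ agrees with its étale version, including at the characteristic [Ge, Theorem 3.1].

If $\ell\ne\operatorname{char}k$, the group is $H^{2d-1}_{\text{ét}}(X,\mu_\ell^{\otimes d})$. This vanishes because $X$ is affine and $2d-1>d$.

If $\ell=\operatorname{char}k$, the group is $H^{d-1}_{\text{ét}}(X,\Omega^d_{\log})$ by [GL]. The Cartier operator $\mathcal C$ gives an exact sequence of étale sheaves
$$0\to\Omega^d_{\log}\to\Omega^d\xrightarrow{1-\mathcal C}\Omega^d\to0.$$
So the group vanishes, because $X$ is affine and $d-1\ge2$.

The last term of the Gersten complex of $\mathbf K^M_d$ is torsion-free. Hence $H^{d-1}(X,\mathbf K^M_d)/\ell$ injects into $H^{d-1}(X,\mathbf K^M_d/\ell)=0$.

(b) Let $J_m=\eta\mathbf K^{MW}_{m+1}$ be the kernel of $\mathbf K^{MW}_m\to\mathbf K^M_m$. Then $(J_m)_{-1}=J_{m-1}$ and $J_0(k)=0$. We claim that $J_1(K)=0$ when $K/k$ has transcendence degree 1.

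This group is generated by the elements
$$\eta[a][b]=(\langle a\rangle-1)[b]=[a](\langle b\rangle-1).$$
They depend only on the square classes of $a$ and $b$, and they vanish if either is a square. If neither is, Tsen's theorem gives a solution of $u^2=av^2+bw^2$ with $v,w\ne0$. After rescaling by squares, $a+b$ is $0$ or $1$. Then $[a][b]=0$, which proves the claim.

So the Gersten complex of $J_d(L)$ vanishes in degrees $d-1$ and $d$, and (b) follows. The same vanishing holds for every strictly $\mathbb A^1$-invariant equivariant quotient of $J_d$. Together with (a), this gives
$$H^{d-1}\big(X,(\mathbf K^{MW}_d/2)(L)\big)=H^{d-1}(X,\mathbf K^M_d/2)=0.\tag{4}$$

(c) Since $-1$ is a square, $2\eta=0$. So $\eta$ induces an epimorphism $\mathbf K^{MW}_d/2\to J_{d-1}$. On $d$-fold contractions evaluated at $k$, it is the isomorphism $GW(k)/2\to W(k)$. Its twisted kernel therefore has no cohomology in degree $d$. By (4), $H^{d-1}(X,J_{d-1}(L))=0$, which proves (c). ∎

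### Proof of Theorem B

Necessity is clear. Put $n=d-1$ and $L=\det E$, and assume $c_n(E)=0$. We construct a section of $\mathcal P_E$ along its Postnikov tower.

The obstruction to a section of $\tau_{\le n-1}\mathcal P_E$ is a class $o\in H^n(X,\mathbf K^{MW}_n(L))$. It vanishes after pullback to $E\smallsetminus0$. So its image in $CH^n(X)$ dies in
$$CH^n(E\smallsetminus0)=CH^n(X)/\mathbb Z\,c_n(E)=CH^n(X).$$
By Lemma 6.3(c), $o=0$.

The obstruction to lifting the resulting section to $\tau_{\le n}\mathcal P_E$ lies in $H^d(X,\pi_n(\mathbb A^n\smallsetminus0)(L))$, which vanishes by (3). The fibres of $\mathcal P_E\to\tau_{\le n}\mathcal P_E$ are $d$-connective, so the section lifts to $\mathcal P_E$. By §5, $E$ has a trivial summand of rank one. ∎

### Proof of Theorem C

Let $E$ and $E'$ be stably isomorphic of rank $d-1$. By Suslin's cancellation theorem in rank $d$ [S2], we have $E'\oplus\mathcal O\cong E\oplus\mathcal O=:P$. So $E=P/e$ and $E'\cong P/e'$ for nowhere vanishing sections $e$ and $e'$. Put $L=\det P$.

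Let $\mathcal G$ be the motivic localization over $X$ of the group scheme $SL(P)$. Let $\alpha:\mathcal G\to\mathcal P_P$ be induced by $\sigma\mapsto\sigma e$. The isomorphisms $\sigma:P/e\to P/\sigma e$ show that the composite $\mathcal G\to\mathcal P_P\to BGL_{d-1}$ is constant with value $E$. It therefore suffices to show that $\alpha$ is onto on homotopy classes of global sections.

**Reduction to cohomology.** Point $\mathcal P_P$ by $e$. By (3) with $n=d$, the map
$$\pi_0\big(\mathcal P_P(X)\big)\to H^{d-1}(X,\mathbf K^{MW}_d(L))$$
is injective. Every class in $H^{d-1}(X,\pi_{d-1}\mathcal G)$ comes from a section of $\tau_{\ge d-1}\mathcal G$, because the map $\tau_{\ge d-1}\mathcal G\to K(\pi_{d-1}\mathcal G,d-1)$ has $d$-connective fibres. So it suffices to prove that
$$\alpha_*:H^{d-1}(X,\pi_{d-1}\mathcal G)\to H^{d-1}(X,\mathbf K^{MW}_d(L))\tag{5}$$
is onto.

**Suslin's matrices.** By [S1], if $(x_1,\dots,x_m)$ is unimodular, then $(x_1,x_2,x_3^2,\dots,x_m^{m-1})$ is the last column of a matrix in $SL_m$. Apply this on the quadric $\sum x_iy_i=1$, which is equivalent to $\mathbb A^m\smallsetminus0$. We get a homomorphism
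$$\beta_m:\mathbf K^{MW}_m\to\pi_{m-1}SL_m.$$
The power map has degree $(m-1)!$ in $GW(k)=\mathbb Z$. So the composite of $\beta_m$ with the projection to $\pi_{m-1}(\mathbb A^m\smallsetminus0)=\mathbf K^{MW}_m$ is multiplication by $(m-1)!$.

**An invariant multiple of $\beta_d$.** Consider the fibre sequence $SL_d\to SL_{d+1}\to\mathbb A^{d+1}\smallsetminus0$. The existence of $\beta_{d+1}$ shows that $d!$ kills the kernel of $\pi_{d-1}SL_d\to\pi_{d-1}SL_{d+1}$.

Conjugation by $h\in GL_d$ extends to conjugation by $\operatorname{diag}(h,\det h^{-1})\in SL_{d+1}$. This matrix is locally a product of elementary matrices, so it acts trivially on the homotopy sheaves of $SL_{d+1}$. Hence $h\cdot a-a$ lies in the above kernel for every local section $a$ of $\pi_{d-1}SL_d$. It follows that $d!\,\beta_d$ takes values in the conjugation invariants.

Local trivializations of $E$ identify $\alpha$ with the last-column map, and the transition functions act on $SL_d$ by conjugation. So $d!\,\beta_d$ glues to a homomorphism $\mathbf K^{MW}_d|_X\to\pi_{d-1}\mathcal G$. The composite
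$$\mathbf K^{MW}_d\to\pi_{d-1}\mathcal G\to\mathbf K^{MW}_d(L)\to\mathbf K^M_d$$
is $d!\,(d-1)!$ times the usual projection.

By Lemma 6.3(b), both projections to $\mathbf K^M_d$ are isomorphisms on $H^{d-1}$. By Lemma 6.3(a), this group is divisible. So (5) is onto, and $E\cong E'$. ∎
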